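\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}

\newcommand\cA{\mathcal A}
\newcommand\cG{\mathcal G}
\newcommand\cH{\mathcal H}
\newcommand\cK{\mathcal K}
\newcommand\cO{\mathcal O}
\newcommand\cP{\mathcal P}
\newcommand\cR{\mathcal R}
\newcommand\cS{\mathcal S}
\newcommand\cT{\mathcal T}
\newcommand\la[1]{\langle #1\rangle}
\DeclareMathOperator\ex{ex}

\begin{document}

\title{Loose Hamiltonian decompositions of dense hypergraphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for all $k>\ell\geq1$ with $(k-\ell)\nmid k$, every large dense $k$-uniform hypergraph without sparse cuts decomposes into Hamiltonian $\ell$-cycles, provided it meets the divisibility conditions and has a fractional decomposition with weights bounded away from zero. The last condition holds for all regular hypergraphs. For these, any positive relative $(\ell+1)$-degree forces a decomposition. For $\ell=1$, vertex degree $(2^{1-k}+o(1))\binom n{k-1}$ does so, which is asymptotically best possible. For all $d>\ell$ we also determine asymptotically the largest number of edge-disjoint Hamiltonian $\ell$-cycles in every hypergraph whose minimum $d$-degree exceeds the Dirac threshold.
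\end{abstract}

\maketitle

\section{Introduction}

A \emph{$k$-graph} $\cH=(V,E)$ is a hypergraph all of whose edges have $k$ vertices. The degree $\deg(S)$ of a set $S\subseteq V$ counts the edges containing it, and $\delta_d(\cH)$ is the smallest degree of a $d$-set. We call $\cH$ \emph{regular} if all vertices have the same degree.

Let $1\leq\ell<k$ and put $q=k-\ell$. Arrange the $n$ vertices of $\cH$ on a circle, where $q\mid n$, and take every $q$-th interval of length $k$. If these $n/q$ intervals are edges, they form a \emph{Hamiltonian $\ell$-cycle}. Throughout the paper we assume that
\[
q\nmid k .
\]
This includes the loose cycles ($\ell=1$, $k\geq3$) and, more generally, all $\ell<k/2$.

The \emph{Dirac threshold} $h_d=h_d(k,\ell)$ is the infimum of all $h$ such that $\delta_d(\cH)\geq h\binom n{k-d}$ forces a Hamiltonian $\ell$-cycle for large $n$ divisible by $q$. H\`an and Schacht~\cite{HS} and K\"uhn, Mycroft, and Osthus~\cite{KMO} determined $h_{k-1}$, and Bu\ss, H\`an, and Schacht~\cite{BHS} showed that $h_1(3,1)=7/16$. Bastos, Mota, Schacht, Schnitzer, and Schulenburg~\cite{BMSSS} extended the latter result to larger $k$.

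\begin{theorem}\label{thm:BMSSS}
If $k\geq4$ and $\ell<k/2$, then $h_{k-2}=\frac{4q-1}{4q^2}$.\qed
\end{theorem}

Lang and Sanhueza-Matamala~\cite{LS} recently determined $h_{k-2}$ whenever $q\nmid k$. They reduce the existence of one cycle to connectivity and a fractional tiling.

For graphs the theory goes far beyond one cycle. K\"uhn and Osthus~\cite{KO13} proved that large dense regular robust expanders of even degree decompose into Hamiltonian cycles. Csaba, K\"uhn, Lo, Osthus, and Treglown~\cite{CKLOT} obtained the same conclusion for large regular graphs of even degree at least $\lfloor n/2\rfloor$. See~\cite{KO14,GKO} for conjectures on hypergraph analogues. Approximate decompositions into Hamiltonian $\ell$-cycles were found by Frieze and Krivelevich~\cite{FK} in pseudorandom hypergraphs. Ferber, Krivelevich, and Sudakov~\cite{FKS} found them when all $(k-1)$-degrees are nearly equal and exceed $(1/2+o(1))n$. Joos, K\"uhn, and Sch\"ulke~\cite{JKS} proved the following result on tight cycles, that is, on $(k-1)$-cycles.

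\begin{theorem}\label{thm:JKS}
Every $k$-graph with $\delta_{k-1}\geq(1/2+o(1))n$ and a spanning $kr$-regular subhypergraph contains $(1-o(1))r$ edge-disjoint tight Hamiltonian cycles.\qed
\end{theorem}

Very recently, Cheng, Glock, and Lane~\cite{CGL} showed that regular $k$-graphs with $k\mid n$ and the same degree condition decompose exactly into perfect matchings.

We obtain exact decompositions into Hamiltonian $\ell$-cycles under much weaker hypotheses. Such a decomposition consists of $N=q|E|/n$ cycles. We call $\cH$ \emph{divisible} if $q\mid n$ and $N$ is an integer.

\begin{theorem}\label{thm:degree}
For every $\gamma>0$ and sufficiently large $n$, every regular divisible $k$-graph $\cH$ on $n$ vertices with
\begin{equation}\label{eq:deg}
\delta_{\ell+1}(\cH)\geq\gamma n^{q-1}\qquad\text{or}\qquad\delta_\ell(\cH)\geq(2^{-q}+\gamma)\binom nq
\end{equation}
decomposes into Hamiltonian $\ell$-cycles.
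\end{theorem}

Thus the $d$-degree threshold for decomposing regular hypergraphs is $0$ for every $d>\ell$. The following two examples show that it is $1$ for $d<\ell$, and that it is $2^{-q}$ for odd $d=\ell$. Let $n$ be a multiple of $2k^2q$.

For $d<\ell$, take a perfect matching $M$ together with all $k$-sets that meet every edge of $M$ in fewer than $\ell$ vertices. Then $\delta_d=(1-o(1))\binom n{k-d}$, but the edges of $M$ lie in no $\ell$-cycle.

For $d=\ell=2j+1$, split $V$ into halves $A$ and $B$, and take the $k$-sets with at most $j$ vertices in $A$ or at most $j$ vertices in $B$. Then $\delta_\ell\geq(2^{-q}-o(1))\binom nq$. Edges of different kinds share fewer than $\ell$ vertices, so a Hamiltonian $\ell$-cycle uses only one kind. Each vertex lies in at least $\lfloor k/q\rfloor$ of its edges, whence $\lfloor k/q\rfloor n/2\leq jn/q$. This contradicts $q\lfloor k/q\rfloor>\ell$.

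Both examples are regular. They become divisible when we delete fewer than $k$ perfect matchings, disjoint from $M$ in the first example, to make the degree a multiple of $k$.

Our main result needs neither regularity nor a degree threshold. Let $\partial\cH$ be the family of $\ell$-sets that lie in an edge. We call $\cH$ an \emph{$\alpha$-expander} if $\delta_1(\cH)\geq\alpha n^{k-1}$ and, for every $\cA\subseteq\partial\cH$ with $|\cA|\leq|\partial\cH|/2$, at least $\alpha|\cA|n^q$ edges contain both a member of $\cA$ and a member of $\partial\cH\setminus\cA$. For $\ell=1$ this just excludes sparse vertex cuts.

An \emph{arc} is an ordering $(v_1,\dots,v_k)$ of an edge. Its \emph{tail} is $(v_1,\dots,v_\ell)$, its \emph{head} is $(v_{q+1},\dots,v_k)$, and it \emph{enters} the vertices $v_{\ell+1},\dots,v_k$. A \emph{circulation of value $t$} is a non-negative weighting $w$ of the arcs with two properties: every ordered $\ell$-set has the same total weight as a tail and as a head, and every vertex is entered with total weight $t$. Write $w(e)$ for the total weight of the orderings of an edge $e$. A circulation with $w(e)=1$ for all edges is a \emph{fractional decomposition}, and its value is necessarily $N$.

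An oriented Hamiltonian $\ell$-cycle is a circulation of value one. So every decomposition gives a fractional decomposition. We prove a robust converse.

\begin{theorem}[Main result]\label{thm:main}
For all $k>\ell\geq1$ with $q\nmid k$ and every $\alpha>0$, the following holds for sufficiently large $n$. If a divisible $\alpha$-expander on $n$ vertices has a fractional decomposition in which every arc has weight at least $\alpha$, then it decomposes into Hamiltonian $\ell$-cycles.
\end{theorem}

Part (i) of the next theorem is a hypergraph analogue of the theorem of K\"uhn and Osthus. Part (ii) replaces the fractional condition by a Hall-type condition when $\ell<k/2$.

\begin{theorem}\label{thm:explicit}
For every $\alpha>0$ there is $\mu>0$ such that a sufficiently large divisible $\alpha$-expander decomposes into Hamiltonian $\ell$-cycles in each of the following cases.
\begin{enumerate}[label=\upshape(\roman*)]
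\item Any two vertex degrees differ by at most $\mu n^{k-1}$.
\item We have $\ell<k/2$, and every $A\subseteq V$ satisfies
\[
\sum_{e\in E}\min\{|e\cap A|,2\ell\}-2\sum_{v\in A}(\deg(v)-N)\geq\alpha\min\{|A|,n-|A|\}\,n^{k-1}.
\]
\end{enumerate}
If $\ell<k/2$, the left-hand side in {\upshape(ii)} is non-negative in every $k$-graph with a decomposition.
\end{theorem}

Finally, let $\nu^*(\cH)$ be the largest value of a circulation with $w(e)\leq1$ for all edges. This linear programming bound limits the number of edge-disjoint Hamiltonian $\ell$-cycles. We show that it is asymptotically attained as soon as the minimum degree exceeds the threshold for a single cycle.

\begin{theorem}\label{thm:packing}
Let $1\leq d<k$ and $\alpha,\varepsilon>0$, and let $n$ be a sufficiently large multiple of $q$. Every $\alpha$-expander $\cH$ on $n$ vertices with $\delta_d(\cH)\geq(h_d+\alpha)\binom n{k-d}$ has $\nu^*(\cH)=\Theta(n^{k-1})$ and contains at least $(1-\varepsilon)\nu^*(\cH)$ edge-disjoint Hamiltonian $\ell$-cycles. If $d>\ell$, or if $d=\ell$ is odd, the expansion hypothesis may be omitted.
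\end{theorem}

In particular, the degree condition behind Theorem~\ref{thm:BMSSS} forces an asymptotically optimal packing. We do not treat the case $q\mid k$, and we do not determine the best constant in Theorem~\ref{thm:degree} for even $d=\ell$.

\section{Main lemmas}

\subsection{Outline of the proof of Theorem~\ref{thm:main}}

We regard the $N$ cycles as colours. What has to be covered exactly once are the edges and the pairs consisting of a colour and a vertex. We use the absorbing method of R\"odl, Ruci\'nski, and Szemer\'edi~\cite{RRS} for all colours at once.

The Reservoir Lemma (Lemma~\ref{lem:res}) sets aside a sparse random set $X$ of edges and pairs. The Absorbing Lemma (Lemma~\ref{lem:abs}) provides coloured paths that can take in every subset of $X$ satisfying the obvious counting conditions. The Path-Tiling Lemma (Lemma~\ref{lem:til}) covers almost everything else. With the help of $X$ we cover what it misses and close each colour into one cycle. The unused part of $X$ is then absorbed.

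This scheme follows the refined absorption of Delcourt and Postle~\cite{DP}. Distributing a remainder along a graph of bounded degree is an idea of Montgomery~\cite{Mo}, and correcting weights before a nibble is in the spirit of~\cite{GKLO}. Our bookkeeping of path ends is related to the tour-trail decompositions in~\cite{LPS}. The flexibility that comes from $q\nmid k$ was exploited in~\cite{KMO,LS}, and blow-ups of sampled subhypergraphs are used in~\cite{LS}. The main new ingredient is an absorber, available in every expander, that takes in prescribed edges and vertices without releasing any edge.

Until the end of Section~\ref{sec:proof} we fix an $\alpha$-expander $\cH=(V,E)$ on $n$ vertices, where $n$ is large in terms of all other constants. From Section~\ref{sec:res} on, $\cH$ satisfies all hypotheses of Theorem~\ref{thm:main}. Implicit constants may depend on $k$ and $\alpha$. Note that $q\geq2$, that $N=\Theta(n^{k-1})$, and that every member of $\partial\cH$ has degree at least $\alpha n^q$.

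A \emph{tuple} is an ordering of a member of $\partial\cH$, and $\cT$ is the set of tuples. A \emph{walk} is a sequence of arcs in which each head is the next tail. We also write it as a sequence of vertices, and it is a \emph{path} if these are distinct. Its first tail and its last head are its \emph{ends}. In the free abelian group on the symbols $[T]$ for tuples and $\la v$ for vertices, we assign to an arc $a=(v_1,\dots,v_k)$ the vector
\[
\beta(a)=[v_{q+1},\dots,v_k]-[v_1,\dots,v_\ell]+\la{v_{\ell+1}}+\dots+\la{v_k}.
\]
For a set $\cO$ of arcs, $\beta(\cO)$ is the sum of these vectors. A circulation of value $t$ is characterised by $\sum_aw(a)\beta(a)=t\sum_v\la v$. We use the same notions in other $k$-graphs.

\subsection{Switching}

A \emph{template} is a finite $k$-graph $\cR$ whose vertex set is partitioned into $W$ and $U\neq\emptyset$ such that the following hold.
\begin{enumerate}[label=(T\arabic*)]
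\item Every vertex, and every member of $\partial\cR$, is contained in an edge whose remaining vertices lie in $U$.
\item Any two edges of $\cR[U]$ are joined by a sequence of edges of $\cR[U]$ in which consecutive edges share at least $\ell$ vertices.
\end{enumerate}
Let $\cR^*$ arise from $\cR$ by replacing each vertex of $U$ with infinitely many \emph{copies}. Its edges are the $k$-sets that project onto edges of $\cR$. A \emph{new} vertex is a copy that has not been used before. An \emph{orientation} of an edge set chooses one ordering of each edge. A finite edge set \emph{realises} a vector $\xi$ if it has orientations $\cO$ and $\cO'$ with $\beta(\cO')-\beta(\cO)=\xi$.

\begin{lemma}[Switching Lemma]\label{lem:switch}
Let $\cR$ be a template. Every integer combination of differences $[T]-[T']$ and $\la u-\la v$ in $\cR^*$ can be realised while avoiding any given finite set of edges.
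\end{lemma}

\begin{proof}
Let $\Lambda$ consist of the vectors that can be realised while avoiding any given finite set of edges. Taking disjoint unions shows that $\Lambda$ is a group, and we write $\equiv$ for congruence modulo $\Lambda$. For the same reason, $\xi\in\Lambda$ as soon as we can avoid any finite set of edges while realising some vector congruent to $\xi$.

First let $T'$ arise from a tuple $T$ by exchanging the entries in positions $i$ and $i+1$. Suppose that $q\nmid i$. By (T1) we can extend $T$ by new vertices to a path with $k$ edges. None of these edges starts in position $i+1$ or ends in position $i$. So replacing $T$ by $T'$ gives a path with the same edges, the same last tuple, and the same entered vertices. These edges realise $[T]-[T']$, and each contains a new vertex. If $q\mid i$, then $q\nmid\ell-i$, and we argue in the same way with a path ending in $T$. Hence $[T]$ depends modulo $\Lambda$ only on the underlying set $S$, and we write $[S]$.

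Next suppose that an $(\ell+1)$-set $S$ lies in infinitely many edges, and let $x,y\in S$ be distinct. Order any such edge so that its head is an ordering of $S-y$, with $x$ in position $q+1$ and $y$ in position $q$. As $q\neq\ell$, both or neither of $x$ and $y$ belong to the tail. Exchanging them preserves the tail as a set and preserves the entered vertices. Therefore
\begin{equation}\label{eq:swap}
[S-x]\equiv[S-y].
\end{equation}

If $S\in\partial\cR^*$ contains a vertex $x\in W$, extend $S$ to an edge by $q$ copies and let $y$ be one of them. Since $q\geq2$, the set $S+y$ lies in infinitely many edges, so $[S]\equiv[S-x+y]$. By induction it suffices to compare sets consisting of copies. By (T1), each of these lies in the blow-up of an edge of $\cR[U]$. Within such a blow-up, \eqref{eq:swap} lets us replace any vertex by any copy from a class not yet represented. So all $\ell$-sets in its shadow are congruent, and by (T2) all tuples of $\cR^*$ are congruent.

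Finally, if $u$ and $v$ lie in infinitely many common edges, put them in positions $\ell$ and $\ell+1$ of such an edge and exchange them. This realises a vector congruent to $\la u-\la v$. Since $k\geq3$, properties (T1) and (T2) now show that all vertices are congruent.
\end{proof}

\begin{fact}\label{fact:edge}
Let $e$ be a $k$-set. The differences $\beta(a)-\beta(a')$ of orderings of $e$ generate a group that contains all differences $[T]-[T']$ and $\la u-\la v$ within $e$. Moreover, the orderings of $e$ form a strongly connected digraph on the tuples in $e$.
\end{fact}

\begin{proof}
Apply Lemma~\ref{lem:switch} to the template with the single edge $e$ and $W=\emptyset$, and project to $e$. This gives the first assertion. If $\cA$ is a weak component of the digraph, the homomorphism with $[T]\mapsto\mathbf 1_\cA(T)$ and $\la v\mapsto0$ vanishes on every $\beta(a)$. It therefore vanishes on every $[T]-[T']$, so the digraph is weakly connected. As in-degrees equal out-degrees, it is strongly connected.
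\end{proof}

\subsection{Connecting}

We call a $k$-graph $\cG$ on at most $n$ vertices \emph{$\kappa$-linked} if it has the following two properties.
\begin{itemize}
\item For every partition of its tuples into $\cA$ and $\cA'$, at least $\kappa\min\{|\cA|,|\cA'|\}n^q$ edges contain tuples from both parts.
\item For every partition of its vertices into $A$ and $A'$, at least $\kappa\min\{|A|,|A'|\}n^{k-1}$ edges meet both parts.
\end{itemize}

\begin{fact}\label{fact:linked}
There is $\kappa=\kappa(k,\alpha)>0$ such that $\cH$ is $\kappa$-linked.
\end{fact}

\begin{proof}
Let $|\cA|\leq|\cT|/2$. Let $\cA_1$ consist of the $\ell$-sets with all orderings in $\cA$, and $\cA_2$ of those with some but not all orderings in $\cA$. One of these families has size at least $|\cA|/(2\,\ell!)$. If it is $\cA_1$, apply the definition of an expander to it. If it is $\cA_2$, count the at least $2^{-k}\alpha|\cA_2|n^q$ edges containing one of its members. This gives the first property. Every vertex is the first entry of at least $\alpha n^{\ell-1}$ tuples. So the second property follows from the first, applied to the tuples whose first entry lies in $A$.
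\end{proof}

A \emph{connection} from a tuple $T$ to a tuple $T'$ is a sequence $Z$ of at least $k$ distinct vertices outside $T\cup T'$ such that $TZT'$ is a walk. The tuples $T$ and $T'$ may overlap.

\begin{lemma}[Connecting Lemma]\label{lem:con}
There are $\rho>0$ and $m_0$, depending only on $k$ and $\alpha$, such that for all $T,T'\in\cT$ and some $m=m(T,T')\leq m_0$ there are at least $\rho n^m$ connections of length $m$ from $T$ to $T'$.
\end{lemma}

\begin{proof}
For constants $\rho_k>\rho_{k+1}>\dots$, let $\cA_j$ be the set of tuples at which, for some $i$ with $k\leq i\leq j$, at least $\rho_jn^{iq-\ell}$ walks with $i$ arcs from $T$ end. There are at least $(\alpha n^q)^k$ walks with $k$ arcs from $T$, and at most $n^{kq-\ell}$ end at any one tuple. So $|\cA_k|\geq\alpha^kn^\ell/2$ for $\rho_k=\alpha^k/2$.

Suppose that $|\cA_j|\leq\frac23|\cT|$. By Facts~\ref{fact:edge} and~\ref{fact:linked}, at least $cn^k$ arcs leave $\cA_j$, where $c=c(k,\alpha)>0$. Hence at least $cn^\ell/2$ tuples outside $\cA_j$ are heads of at least $cn^q/2$ of these arcs each. With $\rho_{j+1}=c\rho_j/(2j)$, these tuples belong to $\cA_{j+1}\supseteq\cA_j$. Thus $|\cA_j|>\frac23|\cT|$ for some bounded $j$.

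The same argument applies to walks ending at $T'$, and the two resulting sets share $\Omega(n^\ell)$ tuples. Concatenating, we obtain $\Omega(n^m)$ walks $TZT'$ with $|Z|=m$, for some bounded $m\geq k$. Only $O(n^{m-1})$ of the sequences $Z$ repeat a vertex or meet $T\cup T'$.
\end{proof}

We also need a fractional counterpart.

\begin{lemma}[Balancing Lemma]\label{lem:bal}
Let $\cG$ be $\kappa$-linked and $\theta>0$. Let $\xi$ be a real vector whose coefficients have absolute value at most $\theta n^q$ at tuples of $\cG$ and at most $\theta n^{k-1}$ at vertices. Suppose that each of these two groups of coefficients sums to zero. Then $\xi=\sum_ay(a)\beta(a)$ for a real weighting $y$ of the arcs with $y(e)=0$ for all edges $e$ and $|y(a)|=O(\theta/\kappa)$.
\end{lemma}

\begin{proof}
For every edge and every two tuples in it, join these tuples by a link of capacity $\theta/\kappa$. By the max-flow min-cut theorem, the tuple part of $\xi$ is the boundary of a flow in this network. The same holds for the vertex part, with links between vertices. By Fact~\ref{fact:edge}, a unit of flow along a link of an edge $e$ is a combination of differences $\beta(a)-\beta(a')$ of orderings of $e$, with coefficients bounded in terms of $k$.
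\end{proof}

\subsection{Reservoir}\label{sec:res}

The \emph{colours} are the elements of $[N]$. A \emph{visit} is a pair $(c,v)\in[N]\times V$, and an \emph{item} is an edge or a visit. The \emph{support} of an edge is the edge itself, and that of $(c,v)$ is $\{v\}$. A path of colour $c$ \emph{covers} its edges and the visits $(c,v)$ of its vertices. Its \emph{terminal} items are its first edge, its last edge, and its last visit. A \emph{system} $\cS$ is a set of coloured paths that cover no item twice, and $\Omega(\cS)$ is the set of items they cover.

For a set $B$ of items, with edges $B_E$ and visits $B_V$, put
\[
\ex(B)=q|B_E|-|B_V|.
\]
We call $B$ \emph{balanced} if $\ex(B)=0$ and the number of its visits of each colour is divisible by $q$. The set of all items is balanced, and so is the set covered by a coloured $\ell$-cycle.

A set of items is \emph{$\gamma$-bounded} if every $(k-1)$-set lies in at most $\gamma n$ of its edges, every colour occurs in at most $\gamma n$ of its visits, and every vertex occurs in at most $\gamma n^{k-1}$ of its visits. In such a set, for $0\leq j<k$, at most $2\gamma n^{k-j}$ supports contain a given $j$-set.

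We shall often place many small structures disjointly. A \emph{task} has a non-empty set of items as its \emph{roots}. A \emph{probe} is a sequence of $s$ vertices and $s$ colours. It \emph{reaches} the following items.
\begin{itemize}
\item The edges that are the disjoint union of a non-empty set of probe vertices and a subset of the support of a single root.
\item The visits with one coordinate from the probe and the other from the probe or from a root.
\end{itemize}
Some probes are \emph{options} of the task, and each option \emph{claims} a set of items that it reaches. A task may ignore part of its probe.

\begin{lemma}[Greedy Lemma]\label{lem:greedy}
For all $b$, $s$, and $\rho>0$ there is $C$ such that the following holds for every fixed $\gamma\in(0,1/C]$. Suppose that every task has at most $b$ roots, every item is a root of at most $b$ tasks, and the set of all roots is $\gamma$-bounded. Suppose that for each task at least a $\rho$-fraction of the probes are options. Let $F$ be a $(1/C)$-bounded set of items. Then we can choose an option for every task so that the claims are pairwise disjoint, avoid $F$, and have a $C\gamma$-bounded union.
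\end{lemma}

\begin{proof}
Here implicit constants may also depend on $b$, $s$, and $\rho$. A uniformly random probe reaches an item of a given $\mu$-bounded set with probability $O(\mu)$. Indeed, a $j$-subset of a root support, with $j<k$, lies in at most $\mu n^{k-j}$ edges of the set, and the probe contains the rest of such an edge with probability at most $(s/n)^{k-j}$. Visits are treated in the same way, using $N=\Theta(n^{k-1})$.

Choose $C_0$ large and then $C$ larger. Treat the tasks in turn, each time choosing uniformly among the options whose claim avoids $F$ and the earlier claims. Stop if the claimed items cease to be $C_0\gamma$-bounded. Before that happens, at least a $\rho/2$-fraction of the probes is available. So every event is at most $2/\rho$ times as likely as it is for a uniform probe.

For a $(k-1)$-set $S$, the conditional probabilities of claiming an edge containing $S$ therefore sum to at most
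\[
\frac2\rho\sum_{S'\subseteq S}2b\gamma n^{k-|S'|}\Big(\frac sn\Big)^{|S|-|S'|}=O(\gamma n).
\]
For the visits of a given colour the corresponding sum is $O(\gamma n+\gamma n^ks/N)=O(\gamma n)$. For the visits at a given vertex it is $O(\gamma n^{k-1})$. These bounds do not depend on $C_0$, and each claim has $O(1)$ items. If the conditional probabilities of a sequence of events sum to at most $x$, then at least $2x$ of them occur with probability at most $e^{-x/6}$, by Freedman's inequality~\cite{Fr}. By the union bound, with high probability the process never stops.
\end{proof}

The \emph{joining task} for paths $P$ and $P'$ of colour $c$ has as its roots the last edge and the last visit of $P$ and the first edge of $P'$. Let $T$ be the last tuple of $P$ and $T'$ the first tuple of $P'$. The options are the probes beginning with a connection $Z$ of length $m(T,T')$ from $T$ to $T'$. Such an option claims the edges of $TZT'$ and the visits in $\{c\}\times Z$. These items are reached, because $|Z|\geq k$.

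\begin{lemma}[Reservoir Lemma]\label{lem:res}
For every $p\in(0,1)$ there are $\rho'=\rho'(k,\alpha,p)>0$ and a $2p$-bounded set $X$ of items with $|\ex(X)|\leq n^{k-1}$ and the following properties.
\begin{enumerate}[label=\upshape(\roman*)]
\item For every joining task, at least a $\rho'$-fraction of the probes are options whose claim lies in $X$.
\item For every edge $e$, at least $\rho'N$ colours $c$ satisfy $\{c\}\times e\subseteq X$.
\item For every visit $(c,v)$, at least $\rho'n^{k-1}$ edges $e\in X$ contain $v$ and satisfy $\{c\}\times(e-v)\subseteq X$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put every item into $X$ independently with probability $p$. Chernoff's inequality gives the boundedness, the bound on $\ex(X)$, and (ii). For (i), fix $c$, $T$, and $T'$. The expected number of connections with claim in $X$ is at least $\rho p^{2m+k}n^m$. An edge with $j\geq1$ vertices outside $T\cup T'$ affects $O(n^{m-j})$ connections, and there are $O(n^j)$ such edges. Each of the $n$ visits of colour $c$ affects $O(n^{m-1})$ connections. The squares of these effects sum to $O(n^{2m-1})$. By McDiarmid's inequality, the count falls below half its mean with probability exponentially small in $n$. The proof of (iii) is the same, and a union bound completes the argument.
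\end{proof}

\subsection{Absorption}

Two systems have the \emph{same ends} if their paths can be matched so that matched paths have the same colour, the same first tuple, and the same last tuple. A system $\cS$ \emph{absorbs} a set $B$ of items disjoint from $\Omega(\cS)$ if some system with the same ends covers exactly $\Omega(\cS)\cup B$.

\begin{lemma}[Absorbing Lemma]\label{lem:abs}
There is $C=C(k,\alpha)$ such that the following holds for every fixed $\gamma\in(0,1/C]$. For every $\gamma$-bounded set $X$ of items there is a system $\cS$ that absorbs all balanced subsets of $X$, and for which $\Omega(\cS)$ is $C\gamma$-bounded and disjoint from $X$.
\end{lemma}

We first construct absorbers for single sets in $\cR^*$, where $\cR$ is a template. By Fact~\ref{fact:edge} and (T2), any two tuples of $\cR[U]$ are joined by a walk in $\cR[U]$. By (T1), every tuple of $\cR$ can be extended forwards and backwards, through vertices of $U$, to a tuple of $\cR[U]$. Replacing the inner vertices of such walks by new copies shows the following.
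\begin{equation}\label{eq:new}
\text{Any two tuples of $\cR^*$ have a connection consisting of new vertices.}
\end{equation}

\begin{claim}\label{cl:exchange}
Let $I$ and $I'$ be disjoint finite sets of vertices of $\cR^*$ with $|I|\equiv|I'|\pmod q$. There are a set $Z$ of new vertices and edge-disjoint paths $P$ and $P'$ with the same ends such that $V(P)=Z\cup I$, $V(P')=Z\cup I'$, and every edge of these paths meets $Z$.
\end{claim}

\begin{proof}
Fix a tuple $T_0$ of $\cR[U]$. For a walk $D$ in $\cR[U]$, let $\nu(D)\in\mathbb Z^U$ count how often it enters each vertex. Let $\Gamma$ be the group generated by the vectors $\nu(D)$ of closed walks at $T_0$. For each tuple $T$ fix a walk $D_T$ from $T_0$ to $T$. The homomorphism with $[T]\mapsto-\nu(D_T)$ and $\la v\mapsto\mathbf 1_v$ sends every $\beta(a)$ into $\Gamma$. By Fact~\ref{fact:edge}, it sends all differences $[T]-[T']$ and $\la u-\la v$ within an edge into $\Gamma$. So $\Gamma$ contains $\nu(a)$ for every arc $a$ and, by (T1) and (T2), every $\mathbf 1_u-\mathbf 1_v$. Hence it contains every vector whose coordinate sum is divisible by $q$.

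Put each vertex of $I$ into an edge with $k-1$ new vertices. Use \eqref{eq:new} to join these edges into a path $P$ that begins and ends with a new copy of $T_0$. Build $P'$ for $I'$ in the same way. Let $x,x'\in\mathbb Z^U$ count the new vertices of $P$ and $P'$ in each class. The order of every path is congruent to $\ell$ modulo $q$, so $x-x'\in\Gamma$. Thus $x+\nu(D)=x'+\nu(D')$ for some closed walks $D$ and $D'$ at $T_0$.

Append lifts of $D$ to $P$ and of $D'$ to $P'$, using new vertices. Then append to both paths $t$ lifts of a fixed closed walk at $T_0$ that enters every vertex of $U$. Both paths now have equally many new vertices in each class. Map the new vertices of $P'$ bijectively to those of $P$, preserving classes and both ends, and otherwise uniformly at random.

It remains to make the paths edge-disjoint. Both have $O(t)$ edges as $t\to\infty$. An edge of $P'$ contains at most one vertex of $I'$ and meets at most one end. So it has $j\geq q-1\geq1$ randomly mapped vertices, and it coincides with a given edge with probability $O(t^{-j})$. If $j<k$, it contains a vertex of $I'$ or of an end. There are only $O(1)$ such edges, each with $O(1)$ possible counterparts in $P$. The expected number of common edges is thus $O(t^{2-k}+t^{-1})$, which is less than one for large $t$.
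\end{proof}

Let $c\neq c'$ be colours. We can give $P$ the colour $c$ and $P'$ the colour $c'$, or the other way round. These two states have the same ends. The first covers $(\{c\}\times I)\cup(\{c'\}\times I')$, the second covers $(\{c\}\times I')\cup(\{c'\}\times I)$, and all other items are common to both. We call this a \emph{$(c,c';I,I')$-exchange}.

\begin{claim}\label{cl:absorber}
Let $B$ be a balanced set of items of $\cR$ with supports in $W$. Given an unlimited supply of new colours, $\cR^*$ contains a finite system that absorbs $B$, in which every visit has a new colour or a vertex outside $W$.
\end{claim}

\begin{proof}
Let $\tau=\sum_{(c,v)\in B_V}\la v$ and fix an orientation $\cO_B$ of $B_E$. Since $\ex(B)=0$, Lemma~\ref{lem:switch} applies to $\tau-\beta(\cO_B)$. It gives an edge set $A$ disjoint from $B_E$, an orientation $\cO_0$ of $A$, and an orientation $\cO_1$ of $A\cup B_E$ with
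\begin{equation}\label{eq:tau}
\beta(\cO_1)=\beta(\cO_0)+\tau.
\end{equation}
Let $s_i(T)$ and $t_i(T)$ count the arcs of $\cO_i$ with tail $T$ and with head $T$, respectively. By \eqref{eq:tau} we have $t_0(T)+s_1(T)=t_1(T)+s_0(T)$.

Choose disjoint tuples $T^-$ and $T^+$ of new vertices. For each $T$, use \eqref{eq:new} to choose $s_0(T)+s_1(T)$ \emph{in-paths} from $T^-$ to $T$ and $t_0(T)+s_1(T)$ \emph{out-paths} from $T$ to $T^+$, all with disjoint interiors of new vertices. For $i\in\{0,1\}$ we form a family $\cP_i$ of paths from $T^-$ to $T^+$. Extend each arc of $\cO_i$ by its own in-path and its own out-path. At each $T$ this leaves $s_{1-i}(T)$ in-paths and equally many out-paths, which we join in pairs.

Each family is edge-disjoint, both have the same size, and $E(\cP_1)$ is the disjoint union of $E(\cP_0)$ and $B_E$. The number of paths of $\cP_i$ through a vertex $v$ is the coefficient of $\la v$ in $\beta(\cO_i)$ plus a number independent of $i$.

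Give the $j$-th path of both families the $j$-th new colour, and let $Q_i$ be the set of visits covered by $\cP_i$. Put
\[
Y=Q_1\setminus Q_0\qquad\text{and}\qquad Y'=(Q_0\setminus Q_1)\cup B_V.
\]These sets are disjoint. By \eqref{eq:tau} they have equally many visits at each vertex, so we may write $Y=\{(c_i,v_i)\}$ and $Y'=\{(c'_i,v_i)\}$ with $c_i\neq c_i'$. Their numbers of visits of any one colour are congruent modulo $q$, because $B$ is balanced and all paths have order $\ell$ modulo $q$.

Choose distinct new vertices $z_i$ and a further new colour $c_0$. For each $i$ take a $(c_i,c'_i;\{v_i\},\{z_i\})$-exchange. For each colour $c$ occurring in $Y\cup Y'$ take a $(c,c_0;I_c,I'_c)$-exchange, where $I_c=\{z_i\colon c_i=c\}$ and $I'_c=\{z_i\colon c'_i=c\}$. In either state, these exchanges together cover each of $(c_i,z_i)$, $(c_i',z_i)$, and $(c_0,z_i)$ exactly once. Apart from items common to both states, they cover $Y$ in the first state and $Y'$ in the second.

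Now $Q_1\cup Y'=Q_0\cup Y\cup B_V$. Hence $\cP_0$, together with the first states of all exchanges, is the required system. It absorbs $B$ by changing to $\cP_1$ and the second states.
\end{proof}

\begin{claim}\label{cl:many}
For every $b$ there are $s$ and $\rho>0$ with the following property. If the roots of a task form a balanced set $B$ of at most $b$ items, then at least a $\rho$-fraction of the probes reach all items of some system that absorbs $B$.
\end{claim}

\begin{proof}
Let $W$ be the union of the supports in $B$, and let $U$ be a sequence of $s_0$ independent uniform vertices. Let $\cR$ consist of $B_E$ and of those edges of $\cH[W\cup U]$ that meet $U$ and whose intersection with $W$ lies in a single support.

There are polynomially many (in $s_0$) requirements for $\cR$ to be a template. Each asks to extend a given vertex or member of $\partial\cH$ to an edge, or to connect two given tuples, through $U$. Split the positions of $U$ not involved in a requirement into $\Omega(s_0)$ blocks of bounded length. By the degree bounds and Lemma~\ref{lem:con}, the blocks meet the requirement independently, each with probability $\Omega(1)$. So for large $s_0$, with probability at least $1/2$ the entries of $U$ are distinct, avoid $W$, and give a template.

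Consequently, a family $\mathcal U\subseteq V^{s_0}$ of density at least $\rho_0=\rho_0(k,\alpha,b)>0$ gives one and the same labelled template $\cR$. There are only boundedly many pairs $(\cR,B)$ up to isomorphism. So Claim~\ref{cl:absorber} needs at most $M$ copies of each vertex and at most $M$ new colours, for some $M=M(k,\alpha,b)$.

By repeated use of Jensen's inequality, as in the theorem of Erd\H os~\cite{Er}, a proportion of at least $\rho_0^{M^{s_0}}$ of all choices of $U_1,\dots,U_{s_0}\in V^M$ satisfy $U_1\times\dots\times U_{s_0}\subseteq\mathcal U$. Put $s=Ms_0$. In all but an $o(1)$-fraction of the probes, the vertices and colours are distinct and do not occur in $B$. Each remaining probe of the above kind contains the required part of $\cR^*$. By the definition of $\cR$, it reaches all items of the system from Claim~\ref{cl:absorber}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:abs}]
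We build a network of bounded degree whose nodes are the items of $X$. For each colour $c$, order the visits of that colour in $X$, and put $q-1$ directed links of type $c$ from each of them to the next. Also take a multigraph on $X$ of absolutely bounded degree in which at least $|A|$ edges leave every set $A$ of at most $|X|/2$ nodes. Such multigraphs are obtained from expander graphs by repeating edges (see~\cite{HLW}). Replace each of its edges by two opposite links of type $0$.

Every link receives a \emph{packet}, consisting of one edge and $q$ visits of one colour. For a link of type $c\neq0$ this colour is $c$, and one of the visits is called the \emph{token}. For a link of type $0$ the colour is arbitrary, and the token is the edge. Packets are balanced. We choose them by Lemma~\ref{lem:greedy}, rooting each task at the initial node of its link and taking the edge and the visits on probe vertices. The packets are then disjoint from each other and from $X$, and their union $Y$ is $O(\gamma)$-bounded.

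The \emph{pool} of a node consists of the node itself and the packets of all incident links. For every node $x$ and every non-empty balanced subset $B$ of its pool, create a task with roots $B$. By Claim~\ref{cl:many} and Lemma~\ref{lem:greedy} we obtain systems $\cS_{x,B}$ absorbing $B$. Their item sets are pairwise disjoint, avoid $X\cup Y$, and have an $O(\gamma)$-bounded union $Y'$.

Let $L\subseteq X$ be balanced. Initially, each node holds the packets of its outgoing links, and it holds itself if it belongs to $L$. Go through the nodes of each colour $c$ in order. Let each pass at most $q-1$ tokens to the next, so that the number of visits of colour $c$ it holds becomes divisible by $q$. The last node then has this property too, since $L$ is balanced.

The set held by any node now has $\ex\in\{-q,0,q\}$, and these numbers sum to zero. By the integral max-flow min-cut theorem, we can make them all zero by passing tokens along some links of type $0$. Thus $L\cup Y$ is partitioned into balanced sets $B_x$, where $B_x$ lies in the pool of $x$.

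Let $\cS_{x,B_x}$ absorb $B_x$ whenever $B_x\neq\emptyset$, and leave the other systems unchanged. The result is a system $\cS_L$ that covers exactly $Y\cup Y'\cup L$ and whose ends do not depend on $L$. So $\cS=\cS_\emptyset$ is as required.
\end{proof}

\subsection{Path-Tiling}

We use the case $\delta=1/2$ of a theorem of Ehard, Glock, and Joos~\cite[Theorem~1.2]{EGJ}.

\begin{theorem}\label{thm:EGJ}
Let $r\geq2$, let $\varepsilon=1/(100r^2)$, and let $\Delta$ be sufficiently large. Let $\cK$ be an $r$-graph with at most $\exp(\Delta^{\varepsilon^2})$ edges, vertex degrees at most $\Delta$, and pair degrees at most $\Delta^{1/2}$. Let at most $\exp(\Delta^{\varepsilon^2})$ functions $f\colon E(\cK)\to\mathbb R_{\geq0}$ be given, each with $\sum f\geq\Delta^{3/2}\max f$. Then $\cK$ has a matching on which each of these functions sums to $(1\pm\Delta^{-\varepsilon})\sum f/\Delta$.\qed
\end{theorem}

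\begin{lemma}[Path-Tiling Lemma]\label{lem:til}
There is $\mu=\mu(k,\alpha)>0$ such that the following holds for every fixed $\delta>0$. If $F$ is a $\mu$-bounded set of items with $|\ex(F)|\leq n^{k-1/2}$, then there is a system avoiding $F$ such that the items outside $F$ that are uncovered or terminal form a $\delta$-bounded set.
\end{lemma}

\begin{proof}
Let $V_c=\{v\colon(c,v)\notin F\}$, and let $\cH_c$ be the $k$-graph on $V_c$ formed by the edges outside $F$. Every edge outside $F$ belongs to $\cH_c$ for $(1-O(\mu))N$ colours $c$. In passing from $\cH$ to $\cH_c$, every tuple in $V_c$ loses $O(\mu n^q)$ edges and every vertex of $V_c$ loses $O(\mu n^{k-1})$ edges. So for small $\mu$ the tuples of $\cH_c$ are those of $\cH$ inside $V_c$, and $\cH_c$ is $(\kappa/2)$-linked. Put
\[
\lambda=\frac{q|E\setminus F|}{\sum_c|V_c|}=1+o(1).
\]

We first share the edges fractionally among the colours. Distribute weight one for each edge $e\notin F$ evenly among the colours $c$ with $e\in\cH_c$. The total weight of colour $c$ is then $\lambda|V_c|/q+\sigma_c$, where $\sigma_c=O(\mu n)$ and $\sum_c\sigma_c=0$. For each pair $\{c,c'\}$, move weight $(\sigma_c-\sigma_{c'})/N$ from $c$ to $c'$, spread evenly over the at least $|E|/2$ common edges of $\cH_c$ and $\cH_{c'}$. This gives weights $x(c,e)=(1+O(\mu))/N$ for $e\in\cH_c$ with
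\[
\sum_cx(c,e)=1\qquad\text{and}\qquad q\sum_ex(c,e)=\lambda|V_c|.
\]

Let $w$ be the given fractional decomposition. In colour $c$, give each ordering $a$ of $e\in\cH_c$ the weight $x(c,e)w(a)$. The resulting sum of the vectors $\beta(a)$ differs from $\lambda\sum_{v\in V_c}\la v$ by $O(\mu n^q/N)$ at tuples and by $O(\mu)$ at vertices. Both groups of errors sum to zero. Lemma~\ref{lem:bal} therefore yields a circulation $w_c$ of value $\lambda$ in $\cH_c$ with
\[
w_c(e)=x(c,e)\qquad\text{and}\qquad\frac\alpha{2N}\leq w_c(a)\leq\frac2N .
\]

Choose an integer $t$ with $1/t\ll\delta$. Let $w_c(T)=\Theta(n^q/N)$ be the total weight of the arcs with tail $T$, which equals that of the arcs with head $T$. Give the walk $a_1,\dots,a_t$ in $\cH_c$, coloured $c$, the weight
\[
\frac{w_c(a_1)}t\prod_{i=2}^t\frac{w_c(a_i)}{w_c(\text{tail of }a_i)}.
\]
For every $i$, the walks of colour $c$ with $a_i=a$ have total weight $w_c(a)/t$. Counting multiplicities, every edge outside $F$ is thus covered with weight $1$, and every visit outside $F$ with weight $\lambda+O(1/t)$. Every item is terminal with weight $O(1/t)$.

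Each walk has weight $O_t(n^{1-k-q(t-1)})$, and a given item lies in $O_t(n^{k-1+q(t-1)})$ coloured walks. Prescribing a second item or a repeated vertex saves a factor $n$ in this count. So discarding the walks that are not paths changes the weight at each item by $O_t(1/n)$, and any two items are covered together with weight $O_t(1/n)$.

Select each coloured path independently with probability $\sqrt n$ times its weight. Let $\cK$ be the hypergraph on the items outside $F$ whose edges are the item sets of the selected paths. The expected number of pairs of selected paths with the same item set is $O_t(n^{2-q(t-1)})=o(1)$. By Chernoff's inequality, with high probability all pair degrees are at most $n^{1/4}$, and each item lies in $(1\pm O(1/t))\sqrt n$ selected paths and is terminal in $O(\sqrt n/t)$ of them. Fix an outcome with these properties and without repeated item sets.

Let $Y$ be the set of edges outside $F$ containing a given $(k-1)$-set, or the set of visits outside $F$ with a given colour or a given vertex. If $|Y|\geq\delta n$, let $f_Y$ count the non-terminal items of a path that lie in $Y$. Then $\sum f_Y\geq(1-O(1/t))\sqrt n\,|Y|$. Apply Theorem~\ref{thm:EGJ} to these functions with $\Delta=(1+O(1/t))\sqrt n$. The resulting matching is a system in which only $O(|Y|/t)$ items of each such $Y$ are uncovered or terminal. Sets $Y$ with $|Y|<\delta n$ need no attention, and the lemma follows.
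\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\mu$ be given by Lemma~\ref{lem:til}, and choose constants
\[
1/n\ll\delta\ll p\ll\mu,\ \alpha,\ 1/k .
\]
Let $X$ be given by Lemma~\ref{lem:res} for $p$, and let $\cS$ be given by Lemma~\ref{lem:abs} for $X$. The set $X\cup\Omega(\cS)$ is $O(p)$-bounded.

We first turn $\cS$ into one path in each colour. Choose one visit of each colour, with the vertices spread evenly over $V$. These visits form a $\gamma$-bounded set for every fixed $\gamma>0$. Using them as roots in Lemma~\ref{lem:greedy}, we find two one-edge paths $e_c$ and $e'_c$ of each colour $c$. These paths form a system whose items avoid $X\cup\Omega(\cS)$ and are $\delta$-bounded.

In each colour $c$, list $e_c$, then the paths of $\cS$ of that colour, and then $e'_c$. Apply Lemmas~\ref{lem:con} and~\ref{lem:greedy} to the joining tasks for consecutive paths, avoiding $X$ and all items covered so far. We obtain a system of paths $P_c$, one of each colour, which contain the paths of $\cS$. Their terminal items form a $\delta$-bounded set.

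Let $F$ consist of $X$ and the items covered by the paths $P_c$. Then $F$ is $O(p)$-bounded, and so it is $\mu$-bounded. Each $P_c$ contributes $-\ell$ to $\ex(F)$, so $\ex(F)=O(n^{k-1})$. Lemma~\ref{lem:til} gives a system $\cP$ outside $F$ for which the remaining uncovered items and the terminal items are $\delta$-bounded.

Next we cover the uncovered items outside $X$, using each as the root of one task. An edge $e$ claims a set $\{c\}\times e\subseteq X$, as in Lemma~\ref{lem:res}(ii). A visit $(c,v)$ claims an edge $e\in X$ containing $v$ together with $\{c\}\times(e-v)\subseteq X$, as in Lemma~\ref{lem:res}(iii). By Lemma~\ref{lem:greedy}, each of these items becomes part of a coloured one-edge path, and the claims are disjoint and $O_p(\delta)$-bounded.

We now have a system that covers all items outside $X$. Its terminal items and its items in $X$ are $O_p(\delta)$-bounded. Order its paths cyclically in each colour. Since $\delta\ll p$, Lemmas~\ref{lem:res}(i) and~\ref{lem:greedy} let us carry out all the joining tasks with unused items of $X$. This produces one $\ell$-cycle in each colour, and no item is covered twice.

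The set $L$ of uncovered items lies in $X$. It is balanced, because the set of all items and the item sets of the cycles are balanced. Hence there is a system with the same ends as $\cS$ that covers exactly $\Omega(\cS)\cup L$. Replace each path of $\cS$ in its cycle by the corresponding path of this system. Every visit is now covered exactly once, so each colour is a Hamiltonian $\ell$-cycle. Every edge is covered exactly once, so these cycles decompose $\cH$.
\end{proof}

\section{Proofs of Theorems~\ref{thm:degree}, \ref{thm:explicit}, and~\ref{thm:packing}}

\begin{proof}[Proof of Theorem~\ref{thm:explicit}]
For (i), give every arc the weight $1/k!$. Heads and tails cancel, and a vertex $v$ is entered with weight $q\deg(v)/k=N\pm\mu n^{k-1}$. The errors sum to zero. For small $\mu$, Fact~\ref{fact:linked} and Lemma~\ref{lem:bal} give a fractional decomposition with all weights at least $1/(2\,k!)$. So Theorem~\ref{thm:main} applies.

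Now let $\ell<k/2$ and put $b(v)=2(\deg(v)-N)$, so that $b(V)=2\ell|E|$. In a decomposition, each edge has exactly $2\ell$ vertices that lie in a second edge of its cycle. A vertex $v$ plays this role in $b(v)$ edges. This proves the last assertion of the theorem.

Assume (ii). For small $\theta>0$ put
\[
b'(v)=\frac{b(v)-2\theta\ell\deg(v)/k}{1-\theta}.
\]
Then $b'(V)=b(V)$ and $b'(v)-b(v)=O(\theta n^{k-1})$. Hence $b'(A)\leq\sum_e\min\{|e\cap A|,2\ell\}$ for all $A\subseteq V$. Taking $A=V-v$ shows that $b'(v)\geq0$. By the max-flow min-cut theorem there are numbers $x(e,v)\in[0,1]$, for $v\in e$, with $\sum_vx(e,v)=2\ell$ and $\sum_ex(e,v)=b'(v)$.

Write each vector $x(e,\cdot)$ as a convex combination of indicators of $2\ell$-sets $J\subseteq e$. Spread the weight of $J$ evenly over the orderings of $e$ whose head and tail make up $J$. Heads and tails cancel, and $v$ is entered with weight $\deg(v)-b'(v)/2$. Take $1-\theta$ times this weighting plus $\theta$ times the uniform weighting $1/k!$. Every vertex is now entered with weight $\deg(v)-b(v)/2=N$, and all weights are at least $\theta/k!$. So Theorem~\ref{thm:main} applies again.
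\end{proof}

\begin{lemma}\label{lem:expander}
Every sufficiently large $k$-graph that satisfies \eqref{eq:deg} is an $\alpha$-expander for some $\alpha=\alpha(k,\gamma)>0$.
\end{lemma}

\begin{proof}
All $\ell$-sets have degree $\Omega(n^q)$, which gives the condition on $\delta_1$. Let $\theta\ll\gamma$, and call an $(\ell+1)$-set \emph{heavy} if its degree is at least $\theta n^{q-1}$. For every $\ell$-set $S$, at least $(1/2+\theta)n$ vertices $v$ make $S+v$ heavy. Indeed, otherwise $\deg(S)\leq\binom{(1/2+\theta)n}q+\theta n^q$ and some $(\ell+1)$-set is not heavy, so both alternatives in \eqref{eq:deg} fail.

Let $\cA$ contain at most half of all $\ell$-sets. The Laplacian of the Johnson graph on the $\ell$-sets has spectral gap $n$. So there are at least $|\cA|n/2$ pairs $S\in\cA$, $S'\notin\cA$ with $|S\cap S'|=\ell-1$. For each pair, at least $2\theta n$ vertices $v$ make both $S+v$ and $S'+v$ heavy. Both sets contain $(S\cap S')+v$, so one of them contains a member and a non-member of $\cA$. Each $(\ell+1)$-set arises in this way from $O(n)$ triples $(S,S',v)$. Hence $\Omega(\theta|\cA|n)$ heavy sets, and therefore $\Omega(\theta^2|\cA|n^q)$ edges, contain a member and a non-member of $\cA$.
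\end{proof}

Theorem~\ref{thm:degree} follows from Lemma~\ref{lem:expander} and Theorem~\ref{thm:explicit}(i).

\begin{proof}[Proof of Theorem~\ref{thm:packing}]
The last assertion follows from Lemma~\ref{lem:expander}, since the second example in the introduction shows that $h_\ell\geq2^{-q}$ for odd $\ell$.

We first find a circulation $w_0$ with $w_0(e)\leq1$ for all edges and with all arc weights bounded away from zero. Choose constants $1/s\ll\zeta\ll\theta\ll\alpha$ with $q\mid s$, and put $g(v)=1-\theta\deg(v)/n^{k-1}$. Sample $s$ vertices independently, with probabilities proportional to $g$. For any $d$-set, $k-d$ independent samples complete it to an edge with probability at least $h_d+\alpha/2$. By McDiarmid's inequality and a union bound, with probability at least $1-\zeta$ the samples are distinct and induce a $k$-graph with minimum $d$-degree at least $(h_d+\alpha/4)\binom s{k-d}$. This remains true conditional on the value of any one sample. In this event, choose an oriented Hamiltonian $\ell$-cycle of the sample.

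Weight each arc by $g(V)/s$ times the probability that it is used. Heads and tails cancel, all weights are $O_s(n^{1-k})$, and $v$ is entered with weight $g(v)\pm\zeta$. Add $\theta k/(q\,k!\,n^{k-1})$ to every arc. Then every vertex is entered with weight $1\pm\zeta$. As $\zeta\ll\theta$, Lemma~\ref{lem:bal} makes these numbers equal while keeping all arc weights $\Omega(\theta n^{1-k})$. Multiplying by a small constant times $n^{k-1}$ gives $w_0$. In particular, $\nu^*(\cH)=\Theta(n^{k-1})$.

Let $w^*$ attain $\nu^*(\cH)$ and put $w=(1-\varepsilon/2)w^*+(\varepsilon/2)w_0$. This circulation has value $t\geq(1-\varepsilon/2)\nu^*(\cH)$, and its arc weights are at least some constant $\alpha_1>0$. Keep each edge $e$ independently with probability $w(e)$. Then delete fewer than $n$ further edges to obtain a divisible $k$-graph $\cG$.

A family $\cA\subseteq\partial\cH$ in the definition of an expander retains fewer than half the expected number of its crossing edges with probability at most $\exp(-\Omega(\alpha_1|\cA|n^q))$. There are at most $n^{\ell a}$ families of size $a$, and $n=o(n^q)$. So with high probability $\partial\cG=\partial\cH$ and $\cG$ is an $\alpha_2$-expander for some constant $\alpha_2>0$.

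Give each ordering $a$ of an edge $e$ of $\cG$ the weight $w(a)/w(e)\geq\alpha_1$. By Hoeffding's inequality, with high probability $q|E(\cG)|/n=(1+o(1))t$, and the equations of a fractional decomposition hold up to $o(n^q)$ at tuples and $o(n^{k-1})$ at vertices. Lemma~\ref{lem:bal} removes these errors and leaves all weights at least $\alpha_1/2$. By Theorem~\ref{thm:main}, $\cG$ decomposes into $(1+o(1))t\geq(1-\varepsilon)\nu^*(\cH)$ Hamiltonian $\ell$-cycles.
\end{proof}

\end{document}
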